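\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ee}{\epsilon}

\begin{document}

\title{Rectifiable Curves in Subcritical Loop Soup Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study shortest paths in clusters of the planar Brownian loop soup, whose critical intensity is $\alpha=1/2$. We prove that there is $\alpha_0<1/2$ such that for every $\alpha\in[\alpha_0,1/2]$, almost surely any two points of a cluster are joined by a rectifiable curve in its closure. The shortest path exponent is therefore exactly $1$ on an interval of subcritical intensities, with no logarithmic correction. The curves are built by steering towards regions where the conditional occupation density is large. The Gaussian free field is used only to verify a condition at one finite scale, which survives a small decrease of the intensity.
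\end{abstract}

\section{Introduction}

The Brownian loop soup with intensity $\alpha$ in a bounded planar domain $D$ is the Poisson process of loops in $D$ with intensity measure
\[
\alpha\int_D\int_0^\infty \PP^t_{z,z}(\,\cdot\,;\ \text{the loop stays in }D)\,\frac{dt\,dz}{2\pi t^2},
\]
where $\PP^t_{z,z}$ is the law of a Brownian bridge \cite{LW04}. Finite chains of intersecting loops form \emph{clusters}. For $\alpha>1/2$ there is a single cluster. For $\alpha\le 1/2$ there are infinitely many, and their outer boundaries are SLE$_\kappa$-type loops with $8/3<\kappa\le4$ \cite{SW12}. In this range the closure of a cluster has zero area and has holes at all scales. In this paper we ask how long a curve in such a set must be.

For a single Brownian path this is Burdzy's problem of the percolation dimension, that is, the smallest dimension of a curve contained in the trace \cite{Bur90}; see also the open problems in \cite{MP10}. Loop-erasure gives the upper bound $5/4$ \cite{Zha11,Bef08}, and the same bound follows for loop soup clusters. For critical percolation and for fractal percolation, the holes force the dimension of every crossing to be strictly larger than $1$ \cite{AB99,Cha96}.

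At $\alpha=1/2$, the isomorphism with the Gaussian free field (GFF) gives more on the lattice. Ding and Li \cite{DL18} proved that with positive probability the critical random walk loop soup crosses an annulus of size $N$ by a path of length $N^{1+o(1)}$. They asked whether there is an analogous result for Brownian loop soups. They also asked whether the shortest crossing has linear length, stating this question for GFF level sets and noting that it applies to loop soups too. Ding and Wirth \cite{DW20} then obtained the bound $N(\log N)^{1/4}$ for level sets of the metric graph GFF. For $\alpha<1/2$ the isomorphism is not available, and we know of no bound in the literature below $5/4$.

We answer the first question of Ding and Li, and the continuum form of the second, both at criticality and on a subcritical interval. A \emph{trace path} is a concatenation of finitely many arcs of the loops, each traversed in either direction. Two points lie in the same cluster exactly when a trace path joins them. Our main result is the following.

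\begin{theorem}\label{thm:main}
There exists $\alpha_0\in(0,1/2)$ such that the following holds for every $\alpha\in[\alpha_0,1/2]$ and every bounded domain $D$. Almost surely, any two points of any cluster of the loop soup are joined by a rectifiable curve in the closure of that cluster.

Moreover, for every compact $H\subset D$ and $\theta\in(0,1)$ there is a random variable $\Theta$, with finite moments of all orders, such that if the two points are joined by a trace path $\gamma\subset H$, then the curve can be chosen with length at most $\Theta\,(\diam\gamma)^\theta$.
\end{theorem}

\begin{remark}
The proof gives no explicit value of $\alpha_0$. We do not know whether the theorem holds for all $\alpha>0$, and we do not settle the problem for a single Brownian path, for which simulations suggest the exponent $1$ \cite{ZDH26}.
\end{remark}

\begin{remark}
We outline the proof. Allow jumps of size $\eta$, and let $F=F(\alpha,\eta)$ be the worst-case cost of crossing a square, per unit of side length. We must bound $F$ uniformly in $\eta$.

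Suppose that $n$ Brownian strands pass near a segment. Bending the segment by the angle $n^{-1/2}$ increases its length by a relative amount of order $n^{-1}$. By bending in the better direction we increase the occupation density along it by a relative amount of order $n^{-3/4}$. Iterating, we find that the expected cost per unit length is $O(1+Fn^{-p})$ for every $p$. This step works for all $\alpha\le1/2$.

It remains to control the squares with few strands. At $\alpha=1/2$ we find trace paths which, at a small scale $\ee$, visit only $o(1/\ee)$ such squares. Such a path uses finitely many loops, so it is likely to be present for $\alpha$ slightly below $1/2$ as well. Together the two steps give an inequality of the type $F\le C+F/2$.
\end{remark}

Two ingredients adapt earlier ideas. The choice between two nearby routes in Section~\ref{sec:first} is modelled on the switching construction of Ding and Goswami \cite{DG19} for Liouville first passage percolation, with a Brownian occupation density in place of the Gaussian field. The estimate in Section~\ref{sec:critical} is a coarse-grained and weighted version of the exploration and Cauchy--Schwarz argument of Ding and Wirth \cite{DW20}. We also rely on results of Aru, Lupu, Sep\'ulveda and Werner, which are stated in Section~\ref{sec:facts}.

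We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. Constants may change from line to line and may depend on fixed exponents. Unless stated otherwise they do not depend on $\alpha\in(0,1/2]$, on $\eta$, on $F$, or on the states defined below. A quantity is \emph{negligible in $t$} if it is $O(t^{-j})$ for every $j$ as $t\to\infty$. We write $\|\cdot\|_j$ for the $L^j$ norm.

\section{Brownian loop soup}

Our configurations consist of a loop soup, sometimes together with further Brownian paths. Trace paths may use arcs of all of these. For a set $U$, a \emph{$U$-component} is an equivalence class for the relation of being joined by a trace path in $U$.

\subsection{Strands}

Squares have sides parallel to the axes and are closed unless stated otherwise. If $Q$ has center $z$ and side $s=s(Q)$, then $aQ$ is the concentric square of side $as$, and
\[
U_Q=\overline{B}(z,2s),\qquad O_Q=B(z,8s).
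\]
We write $Q'\prec Q$ if $\overline O_{Q'}\subset U_Q$. Two squares $Q,Q'$ are \emph{separated} if $\overline O_Q\cap\overline O_{Q'}=\emptyset$.

Each time a path coming from outside $O_Q$ hits $\overline B(z,4s)$, we call its arc from that time until the next exit from $O_Q$ a \emph{strand} of $Q$. Let $n_Q$ be the number of strands. The list $\sigma$ of their pairs of endpoints is the \emph{state} of $Q$. Let $\G_Q$ be generated by the paths not contained in $O_Q$, with the strands deleted.

We use the standard Markov property of Brownian paths and of the loop measure. Given $\G_Q$, the strands are independent Brownian motions conditioned on their exit points, and the loops contained in $O_Q$ form an independent loop soup. We denote this law by $\PP_\sigma$. Under $\PP_\sigma$ the same property holds for every $Q'\prec Q$. If $Q$ and $Q'$ are separated, then anything determined by the paths in $\overline O_{Q'}$ is $\G_Q$-measurable. Hence \emph{probability bounds which are uniform in the state multiply over separated squares}.

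An arc \emph{encircles} $Q$ if it lies in the interior of $Q\setminus\frac34Q$, and it separates $\frac34Q$ from $\partial Q$, as do all sufficiently small uniform perturbations of it. Let $R_Q$ be the number of crossings from $\frac12Q$ to $\partial Q$ made by the paths. The following estimates hold under $\PP_\sigma$, with $Q'\prec Q$ and $\lambda=\log(s(Q)/s(Q'))$.

\begin{enumerate}[(E1)]
\item A strand started at $a$ has expected occupation density $g(x)=G(a,x)\psi(x)/\psi(a)$. Here $G$ is the Green's function of $O_Q$ and $\psi$ is the Poisson kernel at the exit point. If $s(Q)\asymp1$, then on $U_Q$ we have $g\asymp\psi\asymp1$, and both functions have bounded first and second derivatives. We let $u_Q$ be the sum of these densities over all strands, so that $u_Q\asymp n_Q$ on $U_Q$.
\item A strand hits $Q'$ with probability $\lesssim1/\lambda$ and encircles $Q'$ with probability $\gtrsim1/\lambda$. It encircles $Q$ with probability $\gtrsim1$.
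\item The contribution of one strand to $n_{Q'}$ or $R_{Q'}$ is dominated by a geometric variable of mean $C\lambda$. The number of loops in $O_Q$ that contribute is Poisson with mean at most $C\log(2\lambda)$. For every $j$,
\[
\|n_{Q'}\|_j\lesssim(1+n_Q)\lambda,\qquad \|R_Q\|_j\lesssim1+n_Q .
\]
\end{enumerate}
The first two follow from Harnack's inequality and the logarithmic hitting estimate. For (E3), after each crossing a Brownian path leaves $O_Q$ without making another one with probability at least $c/\lambda$. The loop measure of the loops with exactly $i$ crossings is $i^{-1}\operatorname{Tr}\Pi^i$, where $\Pi$ is the sub-Markov kernel between successive crossings. By Harnack's inequality this is at most $Ci^{-1}(1-c/\lambda)^i$. The moment bounds follow. The same argument applies to random walk.

\subsection{The critical soup}\label{sec:facts}

In this subsection $\alpha=1/2$.

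\begin{enumerate}[(F1)]
\item \cite[Theorems 1 and 2]{ALS23} In an open square, the closures of the clusters are pairwise disjoint compact subsets of the square. For each $r>0$ only finitely many have diameter larger than $r$.
\end{enumerate}
Let $\Omega$ be an open square, possibly with two disjoint closed squares removed from it, all with dyadic corners. Give each boundary component the value $0$ or $1$. Add to the soup in $\Omega$ the independent Poisson process of Brownian excursions associated with this boundary condition in \cite{ALS20}. Its intensity is a constant times the excursion measure, restricted to excursions with both endpoints on components of value $1$. Let $\A$ be the closure of the union of the clusters that contain an excursion. A tilde denotes the corresponding object on the metric graph of $M^{-1}\Z^2$, where $M\to\infty$ through powers of $2$.
\begin{enumerate}[(F1)]\setcounter{enumi}{1}
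\item \cite{Lup16}, \cite[Section 2]{ALS20} The metric graph GFF $\phi$ with this boundary condition can be coupled with the paths so that $\tilde\A$ is the set of points connected in $\{\phi\ge0\}$ to a boundary component of value $1$. The field has the strong Markov property at compact sets obtained by exploring it.
\item \cite[Sections 4 and 5]{ALS20} The metric graph loops and excursions, together with $\tilde\A\cup\partial\Omega$, converge jointly in law to their continuum counterparts. The convergence is uniform up to parametrization for the macroscopic paths, and in the Hausdorff metric for the sets. The set $\A$ has zero area. We always use a coupling in which the convergence is almost sure.
\item \cite[Section 3]{LuW18} Suppose that the boundary of a metric graph is split into two parts $\partial_1,\partial_2$ and that the GFF has non-negative boundary values. The probability that the two parts are connected in $\{\phi>0\}$ is
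\[
1-\exp\Big\{-2\sum_{x\in\partial_1,\,y\in\partial_2}C^{\rm eff}(x,y)\phi(x)\phi(y)\Big\},
\]
where $C^{\rm eff}(x,y)$ is the mass of the excursions from $x$ to $y$.
\end{enumerate}

\subsection{Crossing numbers}

Let $\Lambda\ge8$ be a power of $2$, to be fixed in the next lemma. We call $Q^\circ=\Lambda^{-1}Q$ the \emph{core} of $Q$. Let $N_Q$ be the number of $Q$-components that meet both $Q^\circ$ and $\partial Q$. Let $N'_Q$ be the number of clusters of the soup in the interior of $Q$ that meet both $Q^\circ$ and $\partial(\frac12Q)$. A trace path in $\frac12Q$ either uses only loops contained in the interior of $Q$, or it meets a crossing counted by $R_Q$. Therefore
\begin{equation}\label{eq:N}
N_Q\le R_Q+N'_Q,
\end{equation}
and the same holds on the metric graph.

\begin{lemma}\label{lem:cross}
We can fix $\Lambda$ so that the following hold for all $\alpha\le1/2$.
\begin{enumerate}[(a)]
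\item $\PP\{N'_Q\ge j\}\le2^{-j}$ for all $j$. The same is true on the metric graph for large $M$.
\item $\E_\sigma[N_Q^j]\le C_j$ for every $j$ and every state $\sigma$.
\item Almost surely, for each $r>0$ there is $r'>0$ such that the loops of diameter less than $r'$ form no cluster of diameter $r$ or more.
\end{enumerate}
\end{lemma}

\begin{proof}
By monotonicity it suffices to prove (a) for $\alpha=1/2$. Take $\Omega$ to be the interior of $Q$, with boundary value $1$. With probability $c>0$, independently of the loops, an excursion encircles $\frac12Q$. Hence $c\,\PP\{N'_Q\ge1\}\le\PP\{\A\cap Q^\circ\ne\emptyset\}$. By (F3) and conformal invariance the center of $Q$ is almost surely not in $\A$, so the right-hand side is less than $c/4$ for large $\Lambda$. By (F3) the same argument applies on the metric graph for large $M$. The BK inequality for Poisson processes \cite{vdB96} now gives (a).

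By \eqref{eq:N} and (E3), $\|N_Q\|_{2j}\lesssim1+n_Q$. If $Q$ is encircled then $N_Q\le1$, and by (E2) this fails with probability at most $e^{-cn_Q}$. The Cauchy--Schwarz inequality gives (b).

Part (c) is a version of \cite[Lemma 4.5]{BCL16}. Cover the domain by the cores of finitely many squares of side $r/4$. For each of them, consider the event that for every $r'>0$ the loops of diameter less than $r'$ join $Q^\circ$ to $\partial(\frac12Q)$. This is a tail event of probability at most $1/2$, so it has probability $0$.
\end{proof}

\subsection{Dense squares}

We need to recognize from the trace that a square has many strands. For large $L$, the \emph{$L$-marked squares} of $Q$ are $\lceil L^{C_0}\rceil$ squares of side $e^{-L}s(Q)$, with centers equally spaced along the horizontal midline of $\frac12Q^\circ$. The constant $C_0$ is fixed below. We call $Q$ \emph{$L$-dense} if each $L$-marked square is joined to $\partial Q$ by a trace path.

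\begin{lemma}\label{lem:dense}
For a suitable $C_0$, the following hold under $\PP_\sigma$ outside events of probability negligible in $L$.
\begin{enumerate}[(a)]
\item If $n_Q\ge L^2$, then $Q$ is encircled, and for each $L$-marked square $b$ a strand hits the interior of $\frac12b$.
\item If $n_Q\le L^{1/2}$, then $Q$ is not $L$-dense.
\end{enumerate}
\end{lemma}

\begin{proof}
By (E2), part (a) fails with probability $\lesssim L^{C_0}e^{-cL}$.

For (b), surround the marked squares $b_i$ by concentric, pairwise separated squares $Q_i\prec Q$ of side $cL^{-C_0}s(Q)$. By (E3), $n_{Q_i}\le L^{3/4}$ for all $i$, up to a negligible probability. Condition on $\G_{Q_i}$ and suppose that $n_{Q_i}\le L^{3/4}$. By (E2), the strands of $Q_i$ all miss $\Lambda b_i$ with probability at least $1/2$. By (E3), no loop in $O_{Q_i}$ contributes to $R_{\Lambda b_i}$ with probability at least $L^{-C_1}$, where $C_1$ is universal. Finally, $N'_{\Lambda b_i}=0$ with probability at least $1/2$.

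These three events are independent. By \eqref{eq:N}, on their intersection $b_i$ is not joined to $\partial Q$. Multiplying over $i$ gives the bound $\exp\{-L^{C_0-C_1}/4\}$, and we take $C_0=C_1+1$.
\end{proof}

\section{First-moment estimates}\label{sec:first}

Throughout this section $\alpha\le1/2$ and $\eta\in(0,1)$ are arbitrary. For $x,y$ in the same $U_Q$-component, let $d_Q(x,y)$ be the infimum of $\sum_i|x_i-x_{i-1}|$ over finite sequences from $x$ to $y$ in that component with $|x_i-x_{i-1}|\le\eta$. Then $d_Q$ satisfies the triangle inequality, and $d_Q\le d_{Q'}$ if $Q'\prec Q$. Set
\[
X(Q)=\sup\{d_Q(x,y):x\text{ and }y\text{ are joined by a trace path in }Q\},
\]
with $\sup\emptyset=0$. Fix $q=4000$. Let $F=F(\alpha,\eta)$ be the smallest number $F\ge1$ such that
\begin{equation}\label{eq:F}
\PP_\sigma\{X(Q)>tFs(Q)\}\le t^{-q}\qquad\text{for all }t\ge1,\text{ all }Q\text{ with }s(Q)\le1,\text{ and all }\sigma .
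\end{equation}
It is finite, because counting the cells of a grid of mesh $\eta/4$ shows that $X(Q)\le Cs(Q)/\eta$. Note that $\|X(Q)\|_2\le2Fs(Q)$.

All squares below have side at most $1$. In proofs we often rescale the square under consideration to unit size. This changes $\eta$, but \eqref{eq:F} still holds with the same $F$ for that square and all smaller ones.

\subsection{Covering estimates}

Suppose that $x$ and $y$ are joined by a trace path which is covered by the cores of the squares in a finite family $\mathcal B$, where $b\prec Q$ for each $b\in\mathcal B$. Then
\begin{equation}\label{eq:cover}
d_Q(x,y)\le\sum_{b\in\mathcal B}(N_b+1)X(b).
\end{equation}
Indeed, cut the path into finitely many pieces, each starting in some core $b^\circ$ and running until it hits $\partial b$ or ends. Whenever two pieces belong to the same $b$-component for the same $b$, skip the part between them. Each $b$ is then used at most $N_b+1$ times.

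Next, let $s(Q)=1$ and $r\le1/100$. Let $X_r$ be the supremum of $d_Q(x,y)$ over pairs joined by a trace path in $2Q$ of diameter at most $r$. Each such path lies in one of $O(r^{-2})$ fixed squares of side $2r$. So \eqref{eq:F} gives
\begin{equation}\label{eq:small}
\PP_\sigma\{X_r>F\sqrt r\}\lesssim r .
\end{equation}

\begin{lemma}\label{lem:tail}
Suppose that \eqref{eq:F} holds with $(F,q)$ replaced by some $(F',q')$, where $q'\ge4$. Then, with $C$ depending only on $q'$,
\[
\PP_\sigma\{X(Q)>tF's(Q)\}\le Ct^{-1.1q'},\qquad t\ge1 .
\]
\end{lemma}

\begin{proof}
Let $s(Q)=1$, let $t$ be large, and put $K=t^{1/4}$. Cover $Q$ by the cores of $O(K^2)$ grid squares $b$ of side $1/K$. By Lemma~\ref{lem:cross}(b), $N_b+1\le K^{0.1}$ for all $b$, up to a probability negligible in $t$. Call $b$ bad if $X(b)>ctF'K^{-2.1}$. For small $c$, the squares that are not bad contribute at most $tF'/2$ to \eqref{eq:cover}.

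The probability that two separated squares are bad is $\lesssim K^4(tK^{-1.1})^{-2q'}=t^{1-1.45q'}$. If there is no such pair, the number of bad squares is bounded. Then $X(Q)>tF'$ forces $X(b)\gtrsim tF'K^{-0.1}$ for some $b$. This has probability $\lesssim K^2(tK^{0.9})^{-q'}=t^{0.5-1.225q'}$.
\end{proof}

\subsection{Steering}

For a line segment $I$ in any direction, let $Q_I$ be the square of side $2|I|$ centered at its midpoint. We write $n_I,u_I,\G_I$ for the corresponding objects. Fix $p\ge1$ and put $\rho(n)=(2+n)^{-p-1}$. Let $Y(I)$ be the supremum of $d_{Q_I}(x,y)$ over the pairs which are joined by a trace path in $Q_I$ and lie within distance $\rho(n_I)|I|$ of the two respective endpoints of $I$.

\begin{proposition}\label{prop:steer}
There is a constant $B_p\ge1$ such that, with
\[
v(y)=2+(1+y)^{-1/8}+B_pF(1+y)^{-p},
\]
we have for every segment $I$ and every state $\sigma$ of $Q_I$,
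\begin{equation}\label{eq:steer}
\E_\sigma[Y(I)]\le\int_Iv(u_I(x))\,|dx| .
\end{equation}
In particular, $\E_\sigma[Y(I)]\lesssim|I|\big(1+F(1+n_I)^{-p}\big)$.
\end{proposition}

\begin{proof}
If $|I|\le\eta/2$, a single step gives $Y(I)\le2|I|$. By induction over dyadic scales we may therefore assume \eqref{eq:steer} for all segments of length at most $|I|/2$.

Write $n=n_I$. We will prove \eqref{eq:steer} for $n>n_0$, where $n_0$ depends only on $p$. In particular, no constant in that argument depends on $B_p$. For $n\le n_0$ we have $\E_\sigma[Y(I)]\le\E_\sigma[X(Q_I)]\le4F|I|$, which gives \eqref{eq:steer} once $B_p$ is chosen large enough.

Rescale, and choose coordinates in which $I=[0,1]\times\{0\}$. Write $u=u_I$ and $\omega=-v'(n)$. Since $v$ is a positive combination of powers of $1+y$,
\begin{equation}\label{eq:v}
\begin{gathered}
-v'(y)\asymp\omega\ \text{ for }y\asymp n,\qquad
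v''(y)\lesssim\omega/n\ \text{ and }\ v(y)\lesssim n^{9/8}\omega\ \text{ for }y\gtrsim n,\\
F\le v(0)\lesssim n^{p+1}\omega .
\end{gathered}
\end{equation}
Put $\delta=n^{-1/2}$ and $K=2n^4$. Let $I^\pm$ be the polygonal path from $(0,0)$ through $(1/2,\pm\delta)$ to $(1,0)$. Divide each of $I^+$ and $I^-$ into $K$ equal segments $J$.

\medskip\noindent\emph{Reduction to the small segments.}
Let $\mathcal E$ be the event that $n_J\le n^2$ for all $J$, and that each of the following squares is encircled by a strand of $Q_I$:
\begin{itemize}
\item the squares $Q_J$;
\item the squares of side $\rho(n^2)/K$ centered at the endpoints of the segments $J$;
\item the two squares $b_0,b_1$ of side $8\rho(n)$ centered at the endpoints of $I$.
\end{itemize}
By (E2) and (E3), $\PP_\sigma(\mathcal E^c)$ is negligible in $n$.

On $\mathcal E$, choose a point of a strand in each square of the second kind. The strands through the two points belonging to $J$ both meet the arc encircling $Q_J$. So these two points form an admissible pair for $Y(J)$. In the same way, any admissible pair for $Y(I)$ is joined within $b_0$ and $b_1$ to the first and last chosen points. Hence, for either sign,
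\[
Y(I)\le\sum_{J\subset I^\pm}Y(J)+X(b_0)+X(b_1)+X(Q_I)\one_{\mathcal E^c}.
\]
By \eqref{eq:F} and \eqref{eq:v}, the last three terms have expectation $\lesssim Fn^{-p-1}\lesssim\omega$.

For $x\in J$, let $\hat u(x)\le u_J(x)$ be the contribution to $u_J(x)$ of those strands of $Q_J$ that are parts of strands of $Q_I$. Let $\varsigma$ be any random sign which is $\G_J$-measurable for every $J$. Since $v$ is decreasing, the induction hypothesis gives
\begin{equation}\label{eq:reduce}
\E_\sigma[Y(I)]\le\E_\sigma[V^\varsigma]+C\omega,\qquad V^\pm:=\int_{I^\pm}v(\hat u(x))\,|dx| .
\end{equation}

\noindent\emph{Linearization.}
On $J$, the function $\hat u$ is the expected occupation density of the $n$ strands given $\G_J$. Thus $\E_\sigma[\hat u(x)]=u(x)\asymp n$. By (E3), $\hat u(x)$ is a sum of $n$ independent non-negative variables with second moments $\lesssim\log^2n$. Consequently
\[
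\Var\hat u(x)\lesssim n\log^2n,\qquad \PP_\sigma\{\hat u(x)<u(x)/2\}\le e^{-cn/\log^2n}.
\]
Let $\mu^\pm$ be the measure $-\omega^{-1}v'(u(x))|dx|$ on $I^\pm$. Its density is $\asymp1$. Put
\[
T^\pm=\int\hat u\,d\mu^\pm,\qquad a^\pm=\int_{I^\pm}v(u(x))\,|dx| .
\]
Taylor's formula and \eqref{eq:v} give
\begin{equation}\label{eq:lin}
\big\|V^\pm-a^\pm+\omega(T^\pm-\E_\sigma T^\pm)\big\|_1\lesssim\omega\log^2n .
\end{equation}
By (E1), the second derivatives of $v\circ u$ are $O(n\omega)$. The first-order terms in $\delta$ cancel in $a^++a^-$, and the length element of $I^\pm$ is $1+O(\delta^2)$. Therefore
\begin{equation}\label{eq:det}
\tfrac12(a^++a^-)\le\int_Iv(u(x))\,|dx|+Cn^{1/8}\omega .
\end{equation}

\noindent\emph{The choice of sign.}
The variables $T^\pm$ are not $\G_J$-measurable, so we first modify them. Let $\ell(\mu)$ be the total additive functional of the $n$ strands with Revuz measure $\mu$. By Kac's formula, the contribution of a strand started at $a$ has second moment
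\begin{equation}\label{eq:kac}
\frac2{\psi(a)}\iint G(a,x)G(x,y)\psi(y)\,\mu(dx)\mu(dy).
\end{equation}
We have $T^\pm=\sum_J\E_\sigma[\ell(\mu^\pm|_J)\mid\G_J]$. By \eqref{eq:kac}, the differences $\ell(\mu^\pm|_J)-\E_\sigma[\ell(\mu^\pm|_J)\mid\G_J]$ have $L^2$ norm $\lesssim nK^{-1}\sqrt{\log K}$. Two of them are orthogonal if their squares $Q_J$ are separated. Hence $\|T^\pm-\ell(\mu^\pm)\|_2\lesssim n(K^{-1}\log K)^{1/2}$.

Let $\hat\mu^\pm$ be $\mu^\pm$ translated by $(0,\pm100/K)$ and mollified at scale $1/K$, and set $S^\pm=\ell(\hat\mu^\pm)$. For $\mu=\mu^\pm-\hat\mu^\pm$, the integral over $y$ in \eqref{eq:kac} is $O(K^{-1}\log K)$, uniformly in $x$. We conclude that for large $n$,
\begin{equation}\label{eq:TS}
\|T^\pm-S^\pm\|_2\le Cn(K^{-1}\log K)^{1/2}\le1 .
\end{equation}
The supports of $\hat\mu^\pm$ avoid all the discs $\overline O_{Q_J}$. So $S^+$ and $S^-$ are $\G_J$-measurable for every $J$.

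Let $\varsigma$ minimize $a^\pm-\omega(S^\pm-\E_\sigma S^\pm)$, and put $S=S^+-S^-$. We use the identity $2\min(x,y)=x+y-|x-y|$, and the bound $\E|Z+c|\ge\frac12\E|Z|$, valid for centered $Z$ and constant $c$. Then \eqref{eq:reduce}, \eqref{eq:lin}, \eqref{eq:det} and \eqref{eq:TS} give
\begin{equation}\label{eq:gain}
\E_\sigma[Y(I)]\le\int_Iv(u(x))\,|dx|+\omega\Big(Cn^{1/8}-\tfrac14\|S-\E_\sigma S\|_1\Big).
\end{equation}

\noindent\emph{The gain.}
Write $S=\xi_1+\dots+\xi_n$, with one independent term for each strand. By Kac's formula $\|\xi_i\|_4\lesssim1$. We claim that $\Var\xi_i\gtrsim\delta$.

Let $\mu=\hat\mu^+-\hat\mu^-$ and $h(x)=\psi(x)^{-1}\int G(x,y)\psi(y)\mu(dy)$. This is the expected future contribution of the strand when it is at $x$. It\^o's formula for the Doob martingale of $\xi_i$ gives
\[
\Var\xi_i=\int g|\nabla h|^2\gtrsim\int_{U_{Q_I}}|\nabla h|^2,\qquad\text{and}\qquad\operatorname{div}(\psi^2\nabla h)=-2\psi^2\mu .
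\]
Take $f(x)=f_1(x_1)f_2(x_2/\delta)$, with $f_1,f_2$ fixed, smooth and compactly supported. Here $f_1\ge0$ is supported in $[0,1]$ and equals $1$ on $[1/3,2/3]$, while $f_2$ is odd, non-negative on $[0,\infty)$, and equal to $1$ on $[1/4,2]$. Then $f\mu\ge0$ and $\int|\nabla f|^2\lesssim1/\delta$. Hence
\[
1\lesssim2\int f\psi^2\,d\mu=\int\psi^2\,\nabla f\cdot\nabla h\lesssim\delta^{-1/2}(\Var\xi_i)^{1/2},
\]
which is the claim.

It follows that $\Var S\gtrsim n^{1/2}$, and so $\|S-\E_\sigma S\|_4^4\lesssim n+(\Var S)^2\lesssim(\Var S)^2$. By H\"older's inequality, $\|S-\E_\sigma S\|_1\gtrsim n^{1/4}$. The bracket in \eqref{eq:gain} is therefore negative for $n>n_0$.
\end{proof}

\begin{corollary}\label{cor:many}
For each $\beta\in(0,1]$ there is $C_\beta$ such that if $m\ge100$ is an integer and $n_Q\ge m^\beta$, then
\[
\PP_\sigma\big\{X(Q)>s(Q)(m^2+3Fm^{-1/2})\big\}\le C_\beta/m .
\]
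\end{corollary}

\begin{proof}
Let $s(Q)=1$, $n=n_Q$ and $p=6/\beta$. Let $I$ range over the edges of the grid of mesh $1/m$ in $Q$. By (E2) and (E3), the following hold up to a probability negligible in $n$: we have $\sqrt n\le n_I\le n^2$ for all $I$, and strands encircle every $Q_I$ and every square of side $\rho(n^2)/m$ centered at a grid vertex.

Choose a point of a strand near each vertex, as in the previous proof. Every point of $Q$ lies in $\frac34Q_I$ for some $I$. A trace path from that point either stays in $Q_I$, or is joined within $Q_I$ to a chosen point. Hence
\[
X(Q)\le\sum_IY(I)\one_{\{n_I\ge\sqrt n\}}+2\max_IX(Q_I).
\]
By Proposition~\ref{prop:steer} the sum has expectation $\lesssim m(1+Fm^{-3})$. So it exceeds $m^2+F/m$ with probability $\lesssim1/m$. By \eqref{eq:F}, the maximum exceeds $Fm^{-1/2}$ with probability $\lesssim1/m$.
\end{proof}

\section{Critical estimate}\label{sec:critical}

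Let $V=(-1,1)^2$. In what follows $\ee\to0$ through powers of $2$, and
\[
k=\log(1/\ee),\qquad L=k^{1/60}.
\]
A \emph{grid square} has side $\ee$ and center in $(\ee/\Lambda)\Z^2$. The cores of the grid squares tile the plane. We call a trace path \emph{$\ee$-good} if it is contained in $\bigcup_{Q\in\cS}3Q$ for some family $\cS$ of grid squares in $V$ such that:
\begin{itemize}
\item the union of the squares in $\cS$ is connected, and $|\cS|\le\ee^{-1}k^2$;
\item all but at most $\ee^{-1}k^{-1/10}$ of the squares in $\cS$ are $L$-dense.
\end{itemize}
The existence of an $\ee$-good path between two sets is an increasing event, and it is witnessed by finitely many paths.

In this section $\alpha=1/2$. Fix squares $A,A'$ with dyadic corners such that $3A$ and $3A'$ are disjoint subsets of $V$, and let $\Omega=V\setminus(A\cup A')$. Constants may depend on $A$ and $A'$.

\begin{proposition}\label{prop:crit}
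Consider one path sampled from the normalized measure on Brownian excursions from $A$ to $A'$ in $\Omega$, together with an independent critical soup in $\Omega$. With probability tending to $1$ as $\ee\to0$, there is an $\ee$-good path from $3A$ to $3A'$.
\end{proposition}

We work in the setting of Section~\ref{sec:facts}, with boundary value $1$ on $\partial A\cup\partial A'$ and $0$ on $\partial V$. We extend $\phi$ by $1$ to the part of the metric graph in $A\cup A'$, and include this part in $\tilde\A$.

\subsection{Weighted exploration}

A grid square is \emph{inner} if it lies in $V$, at distance at least $\sqrt\ee$ from $\partial V$, and does not meet $2A\cup2A'$. A \emph{cell} of a grid square $Q$ is a connected component of $\tilde\A\cap Q$ that meets $Q^\circ$. Every cell of an inner square reaches $\partial Q$, so there are at most $\tilde N_Q$ of them. A cell is \emph{full} if it meets $\frac12b$ for every $L$-marked square $b$ of $Q$.

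A cell of an inner square gets weight $k^{-2}$ if it is full, and weight $1$ otherwise. All other cells get weight $0$. A \emph{chain} is a sequence of cells in which each cell meets the preceding one at a point of its own core, and the first cell meets $A$ at a point of its own core. Let $T$ be the least total weight of a chain that reaches $A'$. It is finite exactly when $\tilde\A$ connects $A$ to $A'$.

For inner $Q$, let $W_Q$ be the total weight of its cells. Let $\phi_Q$ and $m_Q$ be the averages of $\phi$ and of $\phi\one_{\tilde\A}$ over the vertices in $3Q$. Let $\F$ be generated by $\tilde\A$ and the field on it. Given $\F$, the field outside $\tilde\A$ is a GFF with zero boundary values. Thus $m_Q=\E[\phi_Q\mid\F]$.

\begin{lemma}\label{lem:explore}
For small $\ee$ and large $M$,
\[
\E[T;\,T<\infty]\lesssim\Big(\sum_{Q\text{ inner}}\E[W_Q^2m_Q^2]\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
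The \emph{arrival time} of a cell is the least total weight of the cells preceding it in a chain. A cell with arrival time $\tau$ and weight $w$ is \emph{active} during $[\tau,\tau+w)$. Let $K_t$ be the union of $A$ and the cells that have arrived by time $t$.

We reveal the cells in order of arrival. Each is found by exploring a component of $\{\phi\ge0\}\cap Q$ from a known point, and this also determines its weight. So the strong Markov property holds at $K_t$. Let $\F_t\subset\F$ be the filtration of this exploration.

Fix $t<T$. Suppose that $x\in K_t$ lies in no active cell and that $\phi(x)>0$. Take a grid square whose core contains $x$. Its cell through $x$ has arrived by time $t$, and contains a neighborhood of $x$. Thus $\phi=0$ on $\partial K_t$ outside the active cells.

Let $\nu$ be the measure on metric graph excursions from $A'$ in $\Omega$. Let $t_Q$ be the first arrival time of a cell of $Q$, and for inner $Q$ put
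\[
H_Q=\one_{\{t_Q<T\}}\,\nu\{\text{the excursion reaches }2Q\text{ without previously hitting }K_{t_Q}\}.
\]
Let $h_t^Q$ be the harmonic extension of $\phi\one_{K_t\cap Q}$ from $K_t\cup A'\cup\partial V$. It is subharmonic outside $Q$. Since all revealed values are non-negative, $0\le h_t^Q\le\E[\phi\mid\F_t]$. The mean value inequality gives $\max_{\partial(2Q)}h_t^Q\lesssim\E[\phi_Q\mid\F_t]$. By (F4), on $\{t<T\}$,
\[
\PP\{T<\infty\mid\F_t\}\le2\sum_x\nu\{K_t\text{ is first hit at }x\}\,\phi(x)
\lesssim\sum_{Q\text{ with an active cell}}H_Q\,\E[m_Q\mid\F_t].
\]
In the last sum $H_Q$ is $\F_t$-measurable. The square $Q$ has an active cell for a total time of at most $W_Q$. Taking expectations and integrating over $t$, we get
\[
\E[T;\,T<\infty]\lesssim\sum_Q\E[H_QW_Qm_Q].
\]
By the Cauchy--Schwarz inequality, it remains to prove the deterministic bound $\sum_QH_Q^2\lesssim1$.

For $t_Q<T$, let $\Gamma_Q$ be the set of excursions from $A'$ to $A'$ that meet $K_{t_Q}$, and do so only within $4Q$. Decompose an excursion at its first and last visits to $2Q$. Require the two outer parts to avoid $K_{t_Q}$ outside $2Q$. Each of them then has total mass $H_Q$. Require the middle part to stay in $4Q$ and to surround $Q$. For any endpoints on $\partial(2Q)$, such paths contribute at least $c$ to the Green's function. The middle part meets $K_{t_Q}$, because this set connects $Q$ to $A$. Hence $\nu(\Gamma_Q)\gtrsim H_Q^2$.

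Since the sets $K_t$ increase, $\Gamma_Q$ and $\Gamma_{Q'}$ are disjoint whenever $4Q\cap4Q'=\emptyset$. All these excursions leave $\frac32A'$, and the mass of the excursions that do so is bounded. Thus $\sum_Q\nu(\Gamma_Q)\lesssim1$.
\end{proof}

\begin{lemma}\label{lem:onesquare}
Uniformly over inner squares, $\limsup_{M\to\infty}\E[W_Q^2m_Q^2]\lesssim k^{-3/10}$.
\end{lemma}

\begin{proof}
All estimates are understood after taking $\limsup_{M\to\infty}$. The Gaussian variable $\phi_Q$ has mean in $[0,1]$ and variance $\asymp k$. Hence $\|m_Q\|_j\lesssim\sqrt k$ and $\E[\operatorname{sign}\phi_Q]\lesssim k^{-1/2}$.

Given $\F$, the variable $\phi_Q-m_Q$ is a centered Gaussian. If $m_Q>0$, its variance is bounded. Indeed, $\tilde\A$ then connects $3Q$ to $A\cup A'$, so a random walk spends an expected $O(\ee^2M^2)$ steps in $3Q$ before hitting $\tilde\A$. It follows that $\E[\operatorname{sign}\phi_Q\mid\F]\gtrsim m_Q\wedge1$, and therefore
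\begin{equation}\label{eq:mass}
\E[m_Q\wedge1]\lesssim k^{-1/2}.
\end{equation}
The excursions reaching $Q$ have bounded total mass. So the argument for (E3), with \eqref{eq:N} and Lemma~\ref{lem:cross}(a), gives $\|\tilde N_Q\|_j\lesssim k$.

Let $\mathcal N$ be the event that some cell of $Q$ is not full. We claim that, up to a probability negligible in $k$,
\begin{equation}\label{eq:claim}
\tilde N_Q\le L^3\quad\text{and}\quad m_Q\le L^3\qquad\text{on }\mathcal N .
\end{equation}
On the event in Lemma~\ref{lem:dense}(a) and for large $M$, the approximating metric graph paths also surround the core and hit each $\frac12b$. There is then at most one cell, and it is full. So we may assume that $n_Q<L^2$ in the continuum configuration. A Brownian path enters or leaves a square immediately after hitting its boundary, so $\tilde R_Q\to R_Q$. The first bound in \eqref{eq:claim} now follows from \eqref{eq:N}, (E3) and Lemma~\ref{lem:cross}(a).

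By Lemma~\ref{lem:dense}(b), we may also assume that $Q$ is not $L^4$-dense. Then for some $L^4$-marked square $b$, the set $\A$ misses $\frac12b$, and so does $\tilde\A$ for large $M$. Let $\bar\phi_b$ be the average of $\phi$ over $\frac12b$. When $\tilde\A$ misses $\frac12b$, the conditional law of $\phi_Q-\bar\phi_b$ given $\F$ is symmetric about $m_Q$. Unconditionally, $\phi_Q-\bar\phi_b$ is Gaussian with mean in $[-1,1]$ and variance $\lesssim L^4$. Therefore
\[
\PP\{m_Q>L^3,\ \tilde\A\cap\tfrac12b=\emptyset\}\le2\,\PP\{\phi_Q-\bar\phi_b>L^3\}\le2e^{-cL^2}.
\]
A union bound over $b$ proves \eqref{eq:claim}.

Finally, $W_Q\le\tilde N_Q(k^{-2}+\one_{\mathcal N})$. The moment bounds, \eqref{eq:claim} and \eqref{eq:mass} give
\[
\E[W_Q^2m_Q^2]\lesssim k^{-1}+L^{12}\,\E[m_Q\wedge1]\lesssim k^{-3/10}.\qedhere
\]
\end{proof}

\subsection{Passage to the continuum}

The next lemma lets us replace connected subsets of $\A$ by trace paths.

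\begin{lemma}\label{lem:closure}
Let $S$ be an open square with $\overline S\subset\Omega$. Almost surely, the closures in $S$ of the $S$-components are pairwise disjoint and cover $\A\cap S$.
\end{lemma}

\begin{proof}
Call a maximal arc in $S$ of a path not contained in $S$ a \emph{piece}. Only finitely many pieces meet any compact subset of $S$. In this proof, clusters are those of the soup in $S$. An $S$-component is either a single cluster, or a union of pieces and of clusters that meet these pieces.

By the local finiteness in (F1), the closure in $S$ of an $S$-component is the union of its pieces and of the closures of its clusters. Each point of $\A\cap S$ is a limit of points in components of the second kind. For the same reason, it lies on a piece or in the closure of a cluster.

Distinct clusters have disjoint closures by (F1). It remains to show that a piece which meets the closure of a cluster meets the cluster. The pieces are independent of the soup in $S$. Consider the first time, after a given rational time, at which the path hits the closure of the cluster. Immediately afterwards the path makes arbitrarily small closed curves around the hitting point, and these intersect the cluster.
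\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Let $\mathcal E$ be the event that exactly one excursion joins $A$ and $A'$, and that all the others stay in $\frac32A\cup\frac32A'$. It has positive probability. Given $\mathcal E$, this excursion and the soup have the law in the proposition.

On $\mathcal E$ we have $T<\infty$ for large $M$. By Lemmas~\ref{lem:explore} and \ref{lem:onesquare},
\[
\limsup_{M\to\infty}\PP\{\ee^{-1}k^{-1/10}<T<\infty\}\lesssim k^{-1/20}.
\]
By (F1) applied in $V$, the set $\A$ is at positive distance from $\partial V$. So, by (F3) and Fatou's lemma, with conditional probability $1-o(1)$ given $\mathcal E$ there are infinitely many $M$ for which $T\le\ee^{-1}k^{-1/10}$ and $\tilde\A$ stays at distance $2\sqrt\ee$ from $\partial V$.

For such $M$, take an optimal chain. Keep the part after the last cell whose square meets $2A$, and before the next cell whose square meets $2A'$. This part consists of cells of inner squares. It has at most $\ee^{-1}k^2$ cells, of which at most $\ee^{-1}k^{-1/10}$ are not full.

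Along a subsequence, the list $Q_1,\dots,Q_j$ of their squares and the set of indices of the full cells are constant. We may also assume that the cells converge to connected compact sets $\Gamma_i\subset\A\cap Q_i$. Consecutive sets $\Gamma_i$ intersect. If the $i$th cell is full, then $\A$ meets the interior of every marked square of $Q_i$, so $Q_i$ is $L$-dense.

Let $S_i$ be the interior of $2Q_i$. By Sierpi\'nski's theorem, a continuum has no non-trivial partition into countably many closed sets. So Lemma~\ref{lem:closure} shows that $\Gamma_i$ lies in the closure of a single $S_i$-component $\Sigma_i$.

Take $x\in\Gamma_i\cap\Gamma_{i+1}$, and an open square $S\subset S_i\cap S_{i+1}$ with rational corners that contains $x$. Then $x$ is in the closure of an $S$-component. By the disjointness in Lemma~\ref{lem:closure}, this component is contained in both $\Sigma_i$ and $\Sigma_{i+1}$. Hence $\bigcup_i\Sigma_i$ contains a trace path from $3A$ to $3A'$, and it is $\ee$-good. For small $\ee$ the squares $S_i$ avoid $\frac32A\cup\frac32A'$, so the other excursions are not used.
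\end{proof}

\section{Intrinsic length}

We now combine the estimates of the last two sections to bound $F$, and then prove Theorem~\ref{thm:main}.

\subsection{Length of good paths}

A good path depends on the whole configuration, so we need a bound that holds for all such paths at once. We use Martin's estimate for greedy lattice animals \cite[Theorem 2.3]{Mar02}. If $(\zeta_x)_{x\in\Z^2}$ are i.i.d.\ and non-negative, then
\begin{equation}\label{eq:animal}
\E\Big[\max_{\mathcal A}\sum_{x\in\mathcal A}\zeta_x\Big]\le Cj\int_0^\infty\PP\{\zeta_0>t\}^{1/2}\,dt,
\end{equation}
where the maximum is over connected sets $\mathcal A$ of $j$ sites containing the origin.

\begin{lemma}\label{lem:good}
Let $\alpha\le1/2$, and let $Q_0$ be a square, rescaled so that $2Q_0=\overline V$. For every state $\sigma$ of $Q_0$, with $\PP_\sigma$-probability at least $1-C/k$, any two points $x,y$ on any $\ee$-good path satisfy
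\[
d_{Q_0}(x,y)\le k^{204}+3Fk^{-1/20}.
\]
\end{lemma}

\begin{proof}
For a grid square $Q\subset V$, let $\hat Q=3\Lambda Q$, which has core $3Q$. Put
\[
Z_Q=\frac{(N_{\hat Q}+1)X(\hat Q)}{F\ee}.
\]
By \eqref{eq:F} and Lemma~\ref{lem:cross}(b), $\PP_\sigma\{Z_Q>t\mid\G_{\hat Q}\}\lesssim t^{-2000}$. Call $Q$ \emph{exceptional} if $Z_Q>k^{1/20}$, or if $Q$ is $L$-dense and $Z_Q>k^{202}/F+k^{-4}$.

Given $\G_{\hat Q}$, the probability that $Q$ is exceptional is $\lesssim k^{-100}$. For the first alternative this is the tail bound. For the second, suppose first that $n_{\hat Q}\ge L^{1/4}$. Then we apply Corollary~\ref{cor:many} with $m=\lceil k^{100}\rceil$ and $\beta=10^{-5}$, and use that $N_{\hat Q}\le k$ up to a negligible probability. If instead $n_{\hat Q}<L^{1/4}$, then by (E3) and Lemma~\ref{lem:dense}(b) the probability that $Q$ is $L$-dense is negligible.

Thus $\zeta_Q=Z_Q\one_{\{Q\text{ exceptional}\}}$ has conditional tail at most $C\min(k^{-100},t^{-2000})$. Split the grid into a bounded number of translates of a square sublattice, on each of which the squares $\hat Q$ are separated. On each translate the $\zeta_Q$ are dominated by i.i.d.\ variables with this tail. For any family $\cS$ as in the definition of a good path, its members in one translate lie in a connected set of $O(\ee^{-1}k^2)$ sites containing a fixed site. By \eqref{eq:animal},
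\[
\E_\sigma\Big[\max_{\cS}\sum_{Q\in\cS}\zeta_Q\Big]\lesssim\ee^{-1}k^{2}k^{-49}.
\]
So this maximum is at most $\ee^{-1}k^{-1}$ with probability at least $1-C/k$. On that event, \eqref{eq:cover} gives
\[
d_{Q_0}(x,y)\le F\ee\sum_{Q\in\cS}Z_Q\le Fk^{-1/10}k^{1/20}+k^2(k^{202}+Fk^{-4})+Fk^{-1}.\qedhere
\]
\end{proof}

\subsection{Lowering the intensity}

\begin{proposition}\label{prop:contract}
For every $\delta>0$ there are $\alpha_0<1/2$ and $B\ge1$ such that for all $\alpha\in[\alpha_0,1/2]$, all $\eta$, all squares $Q$ with $s(Q)\le1$, and all states $\sigma$,
\[
\PP_\sigma\{X(Q)>s(Q)(B+F/4)\}\le\delta .
\]
\end{proposition}

\begin{proof}
Rescale so that $2Q=\overline V$. Corollary~\ref{cor:many}, with $\beta=1$ and $m$ large, covers all states with $n_Q\ge m$. So it suffices to treat one fixed value $n_Q=n$.

The variable $X(Q)$ depends on a strand only through its part between the first and last visits to $U_Q$. By Harnack's inequality, the laws of this part for different endpoints are comparable. At the cost of a factor $C^n$, we may therefore take the strands to be Brownian motions started uniformly on their starting circle. This is a mixture of the laws $\PP_\sigma$, so all our estimates apply to it.

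Construct the $\alpha$-soup from the critical soup by keeping each loop with probability $2\alpha$. We choose a sequence of parameters. Each choice discards an event of arbitrarily small probability, uniformly in $\alpha$ and $\eta$.

\medskip\noindent\emph{Finitely many arcs.}
By \eqref{eq:small}, choose $r$ so that $X_{2r}\le F/16$ with high probability. By Lemma~\ref{lem:cross}(c), the critical configuration contains finitely many \emph{large} paths, namely the strands and the loops above some random diameter, such that every trace path of diameter at least $r$ meets one of them. Cut the large paths into finitely many arcs of diameter less than $r$, and let $\mathcal P$ be the set of endpoints.

For each pair of points of $\mathcal P$ that is joined in $V$ in the critical configuration, fix one trace path in $V$ joining them. List all the arcs of all these trace paths as $\gamma_1,\dots,\gamma_J$. This list does not depend on $\alpha$ or $\eta$. Suppose that the large loops, and the loops carrying the $\gamma_i$, are kept. Each end of a trace path in $Q$ of diameter more than $r$ is then joined to $\mathcal P$ by a trace path of diameter at most $2r$. Hence, writing $x_i,y_i$ for the endpoints of $\gamma_i$,
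\begin{equation}\label{eq:arcs}
X(Q)\le2X_{2r}+\sum_{i=1}^Jd_Q(x_i,y_i).
\end{equation}
Choose $J_0$ so that $J\le J_0$ with high probability. Then choose $r'$ so that $X_{r'}\le F/(64J_0)$ with high probability.

\medskip\noindent\emph{Good paths at criticality.}
Take an initial and a final subarc of $\gamma_i$, each of diameter at most $r'$. Almost surely, the position of a Brownian path at any rational time is surrounded by arbitrarily small closed curves that the path makes just afterwards. So there are squares $A,A'$ as in Section~\ref{sec:critical} such that $\gamma_i$ visits both, the initial subarc surrounds $3A$ but not $3A'$, and the final subarc surrounds $3A'$ but not $3A$. Any trace path from $3A$ to $3A'$ meets both subarcs. Also, $\gamma_i$ contains an excursion from $A$ to $A'$ in $\Omega=V\setminus(A\cup A')$.

For fixed $A,A'$, the configuration contains finitely many such excursions. They are independent of the soup in $\Omega$. By the last-exit decomposition, each has a law absolutely continuous with respect to the excursion measure. So the conclusion of Proposition~\ref{prop:crit} holds for each of them. There are only countably many pairs $A,A'$. Hence, with probability tending to $1$ as $\ee\to0$, for every $i\le J$ the critical configuration has an $\ee$-good path meeting both subarcs of $\gamma_i$.

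Fix $\ee$ so small that this event has high probability, that the event in Lemma~\ref{lem:good} has high probability, and that $3k^{-1/20}\le1/(32J_0)$.

\medskip\noindent\emph{Thinning.}
The large paths, the arcs $\gamma_i$, the good paths, and the trace paths showing that their squares are dense involve only finitely many loops. Their number does not depend on $\alpha$ or $\eta$. Choose $\alpha_0<1/2$ so that for $\alpha\ge\alpha_0$ all of them are kept with high probability. The good paths are then good in the $\alpha$-configuration, and Lemma~\ref{lem:good} gives
\[
d_Q(x_i,y_i)\le2X_{r'}+k^{204}+3Fk^{-1/20}\le k^{204}+\frac F{16J_0}.
\]
By \eqref{eq:arcs}, $X(Q)\le J_0k^{204}+F/4$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:tail} there is a universal $t_0\ge2$ such that
\begin{equation}\label{eq:half}
\PP_\sigma\{X(Q)>t(F/2)s(Q)\}\le t^{-q}
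\end{equation}
for all $t\ge t_0$. Take $\alpha_0$ and $B$ from Proposition~\ref{prop:contract} with $\delta=t_0^{-q}$, and let $\alpha\in[\alpha_0,1/2]$. Suppose that $F>4B$. Then $B+F/4<F/2$, so the proposition gives \eqref{eq:half} for $1\le t\le t_0$ as well. This contradicts the minimality of $F$. We conclude that
\[
F(\alpha,\eta)\le4B\qquad\text{for every }\eta\in(0,1).
\]
Repeated use of Lemma~\ref{lem:tail} now gives $\|X(Q)\|_j\le C_js(Q)$ for every $j$, uniformly in $\eta$ and in the state.

As $\eta\downarrow0$, the variable $X(Q)$ increases to a limit $X^0(Q)$, which satisfies the same moment bounds. Suppose that $x$ and $y$ are joined by a trace path in $Q$. For each $\eta$ there is a polygonal path from $x$ to $y$, of length at most $X^0(Q)+\eta$, which stays within distance $\eta$ of their cluster. By the Arzel\`a--Ascoli theorem and the lower semicontinuity of length, the closure of the cluster contains a curve from $x$ to $y$ of length at most $X^0(Q)$.

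Now consider the soup in $D$ and a compact set $H\subset D$. By conditioning on $\G_Q$, the moment bounds apply to every small square with $\overline O_Q\subset D$. For each integer $i\ge i_0(H)$, fix $O(4^i)$ such squares of side $2^{1-i}$, so that every subset of $H$ of diameter at most $2^{-i}$ lies in one of them. Let $\Theta_i$ be the maximum of $X^0$ over these squares. If $j(1-\theta)>2$, then
\[
\E\Big[\sup_{i\ge i_0}(2^{\theta i}\Theta_i)^j\Big]\lesssim\sum_i4^i\,2^{-(1-\theta)ij}<\infty .
\]
This gives the length bound for trace paths of diameter at most $2^{-i_0}$. For larger trace paths, cover $H$ by the cores of finitely many small squares $b$. As in \eqref{eq:cover}, we obtain a curve of length at most $\sum_b(N_b+1)X^0(b)$, and this sum has all moments. Every trace path lies in a compact subset of $D$, so the first assertion follows by exhausting $D$.
\end{proof}

\end{document}
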